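\documentclass[11pt]{article}
\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{amssymb}
\usepackage{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}

\begin{document}
\title{Hadwiger's conjecture for large minors from a minor-closed class}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every graph of chromatic number $k$ contains as a minor every $k$-vertex graph whose Hadwiger number is at most $k^{1/C}$, where $C$ is an absolute constant. This settles Seymour's $H$-Hadwiger conjecture for all sufficiently large graphs $H$ in any proper minor-closed class, and in particular for all large planar graphs. We also prove the conjecture of Woodall and Seymour on $K_{s,t}$-minors for $t\ge Cs\log s$, improving the range $t\ge C(s\log s)^3$ due to Kostochka.
\end{abstract}

Suppose that a graph $G$ has chromatic number $k$. Which graphs on $k$ vertices must occur in $G$ as minors? Hadwiger conjectured that all of them do. This is true for $k\le 6$ \cite{RST}, and Norin and Steiner \cite{NS} proved that $G$ always has a complete minor of order $\Omega(k)$, but arbitrarily large counterexamples to the conjecture itself were recently announced in \cite{OAI}. It remains to understand the question for individual graphs, a problem proposed by Seymour (see \cite{NT}). The \emph{$H$-Hadwiger conjecture} for a graph $H$ states that every graph of chromatic number at least $|V(H)|$ has an $H$-minor. The complete graph on $|V(H)|-1$ vertices shows that no smaller number can work.

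The conjecture is easy for forests, but it is known for few other large graphs. The case $H=K_{s,t}$ is an earlier conjecture of Woodall \cite{W} and Seymour. Kostochka \cite{K10,K14} proved it for $t\ge C(s\log s)^3$. Norin and Turcotte \cite{NT} proved the $H$-Hadwiger conjecture for all large bipartite graphs $H$ of bounded maximum degree in a subgraph-closed class with strongly sublinear separators. They did so by finding a vertex of degree at most $|V(H)|-2$ in every graph with no $H$-minor, and showed that this stronger conclusion fails if any of their three hypotheses is dropped. For an arbitrary planar graph $H$ on $k$ vertices, the best bound we know of on the chromatic number forcing an $H$-minor is $(3/2+o(1))k$. It follows from the density theorem of Haslegrave, Kim and Liu \cite{HKL}.

We show that the conjecture holds for every graph $H$ whose order is at least a fixed power of its Hadwiger number $h(H)$, the order of its largest complete minor.

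\begin{thm}\label{th1}
There is an absolute constant $C$ with the following property. If $H$ is a graph on $k\ge h(H)^C$ vertices, then every graph of chromatic number at least $k$ contains $H$ as a minor.
\end{thm}

Thus the conjecture has only finitely many exceptions in any proper minor-closed class. It also holds for all large $k$-vertex graphs of treewidth less than $k^{1/C}-1$. We derive Theorem \ref{th1} from a more general statement. Here and below $c=10^{-4}$.

\begin{thm}\label{th2}
Let $k$ be sufficiently large and let $\ln k\le L\le k^{c/100}$. Let $H$ be a graph on $k$ vertices with a set $S$ of at most $k/L^{70}$ vertices such that $H-S$ has average degree at most $L$, and all components of $H-S$ have at most $k^c$ vertices. Then every graph of chromatic number at least $k$ contains $H$ as a minor.
\end{thm}

Theorem \ref{th2} also covers all large members of any subgraph-closed class with strongly sublinear separators. So for the coloring problem, the assumptions in \cite{NT} that $H$ is bipartite and has bounded degree can both be removed. For complete bipartite graphs a part of the argument gives a better range. We write $K_s\vee F$ for the graph obtained from $F$ by adding $s$ vertices adjacent to each other and to all of $F$.

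\begin{thm}\label{th3}
There is an absolute constant $C$ such that for $s\ge 2$ and $t\ge Cs\ln s$, every graph of chromatic number at least $s+t$ contains $K_s\vee\overline{K_t}$, and hence $K_{s,t}$, as a minor.
\end{thm}

Our constants are far from optimal, and the theorems do not decide the conjecture for $K_{t,t}$ or for bounded degree expanders.

The main idea comes from the proof of the Kostochka--Thomason theorem by Alon, Krivelevich and Sudakov \cite{AKS}. They choose branch sets one at a time as small random sets, each having few non-neighbors and not lying inside the non-neighborhood of any earlier set, and connect them by short paths. We apply this procedure to graphs of independence number $a$, where it gives small complete minors with branch sets of size $O(\sqrt a)$. A color class can use up $a$ vertices, so for large $a$ a branch set is much cheaper than a color. This forces a counterexample to contain a clique of order $(1-o(1))k$, and from there we reach the exact bound. The reduction to small dense subgraphs, and the coloring of small graphs by removing maximum independent sets, follow Norin, Postle and Song \cite{NPS}.

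All graphs are finite and simple. We write $|G|$, $\delta(G)$, $\alpha(G)$, $\omega(G)$ and $\chi(G)$ for the order, minimum degree, independence number, clique number and chromatic number of $G$. The integer $k$ is always sufficiently large, and a graph is \emph{fragmented} if all its components have at most $k^c$ vertices. Our proofs rely on the following known results.

\begin{itemize}
\item[(A)] (Kostochka \cite{K84} and Thomason \cite{T84}, in the form given in \cite{AKS}.) If $d$ is a large integer, then every graph of average degree at least $2d$ has a complete minor of order at least $d/(10\sqrt{\ln d})$. The first step of the proof in \cite{AKS} shows that it also has a $d/3$-connected minor with at most $2d$ vertices and minimum degree at least $2d/3$.
\item[(B)] (Norin, Postle and Song \cite{NPS}, a special case of their density increment theorem.) There is a constant $C_0$ such that every graph of average degree at least $d\ge C_0$, with no minor of average degree at least $D$, has a subgraph with at most $C_0D^3/d^2$ vertices and average degree at least $d^2/(C_0D)$. By passing to a further subgraph and doubling $C_0$, we may take the last bound to hold for the minimum degree.
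\item[(C)] (Thomas and Wollan \cite{TW}.) In a $10p$-connected graph, any $p$ disjoint pairs of vertices can be joined by $p$ disjoint paths.
\item[(D)] (Kawarabayashi \cite{Kaw}.) Call a graph \emph{$k$-minimal} if it has chromatic number $k$, is not complete, and all its proper minors are $(k-1)$-colorable. Every $k$-minimal graph is $2k/27$-connected.
\item[(E)] (Gallai \cite{G}.) If the complement of $G$ is connected, and deleting any vertex of $G$ lowers its chromatic number, then $|G|\ge 2\chi(G)-1$.
\end{itemize}

If the $H$-Hadwiger conjecture fails for a graph $H$ on $k$ vertices, then a counterexample $G$ minimizing $|V(G)|+|E(G)|$ is $k$-minimal. Such a graph has $\delta(G)\ge k-1$, and
\begin{equation}\label{univ}
\text{at least $3k-2|G|$ vertices of $G$ are adjacent to all other vertices.}
\end{equation}
Indeed, let $G_1,G_2,\ldots$ be the subgraphs of $G$ induced by the components of its complement. Their chromatic numbers sum to $k$, and (E) applies to each of them. Hence $3\chi(G_i)-2|G_i|\le 2-\chi(G_i)$. The right hand side is $1$ if $G_i$ is a single vertex and at most $0$ otherwise, so summing over $i$ gives (\ref{univ}).

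We begin with the lemma on random branch sets.

\begin{lemma}\label{le1}
Let $n$ be sufficiently large and let $a,m\le n^{1/100}$ be positive integers. Every graph $G$ on $n$ vertices with $\alpha(G)\le a$ has a $K_m$-minor in which each branch set has at most $3\sqrt a$ vertices.
\end{lemma}
\begin{proof}
We first use dependent random choice (see \cite{FS}) to find vertices that are easy to connect. By Tur\'an's theorem, $G$ has average degree at least $n/a-1\ge n/(2a)$. Pick four vertices uniformly and independently. By convexity, their common neighborhood has expected size at least $n/(2a)^4$. The expected number of pairs in it with fewer than $\sqrt n$ common neighbors in $G$ is at most $\binom n2 n^{-2}<1$. Deleting a vertex from each such pair, we obtain for some choice a set $U_0$ with $|U_0|\ge n/(2a)^4-1\ge n^{0.8}$, in which every two vertices have at least $\sqrt n$ common neighbors in $G$.

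Put $q=n^{-0.4/a}$. As long as some vertex of $U_i$ is non-adjacent to more than $q|U_i|$ other vertices of $U_i$, let $U_{i+1}$ be the set of these non-neighbors. The process stops after fewer than $a$ steps, since otherwise it produces an independent set of size $a+1$. The final set $W$ satisfies $|W|\ge q^a|U_0|\ge n^{0.4}$, and each of its vertices has at most $q|W|$ non-neighbors in $W$.

Let $b=\lceil\sqrt a\rceil$. For $B\subseteq W$, denote by $A(B)$ the set of vertices of $W\setminus B$ with no neighbor in $B$. We construct disjoint nonempty sets $B_1,\ldots,B_m\subseteq W$ of size at most $b$, with an edge between every two of them, such that $|A(B_j)|\le q^{b/2}|W|$ for all $j$. Given $B_1,\ldots,B_{i-1}$, let $B$ consist of $b$ independent uniform samples from $W$. The expectation of $|A(B)|$ is at most $q^b|W|$, so Markov's inequality gives
$$
\Pr\big[|A(B)|>q^{b/2}|W|\big]\le q^{b/2}\le e^{-1/a}\le 1-\frac1{2a}\,.
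$$
For each $j<i$ we have
$$
\Pr[B\subseteq A(B_j)]\le q^{b^2/2}\le n^{-0.2}\,.
$$
Also, $B$ meets an earlier set with probability at most $mb^2/|W|\le 4n^{-0.38}$. Since $mn^{-0.2}+4n^{-0.38}<1/(2a)$, some $B$ avoids all these events. It is disjoint from each earlier $B_j$ and not contained in $A(B_j)$, so it sends an edge to $B_j$. We take it as $B_i$.

Finally, order each $B_i$, and add to it a common neighbor of every two consecutive vertices. Fewer than $2bm<\sqrt n$ vertices are used altogether, so each added vertex can be chosen to be new. The resulting sets are connected and have size at most $2b-1\le 3\sqrt a$.
\end{proof}

The next lemma says that a small graph excluding a fragmented minor needs few colors outside a set of about the size of that minor.

\begin{lemma}\label{le2}
Let $r\ge k^{1-c}$, and let $F$ be a fragmented graph on at most $r$ vertices. If $|G|\le k^{1+c}$ and $G$ has no $F$-minor, then there is $X\subseteq V(G)$ with $|X|\le 7r/6$ and $\chi(G-X)\le r/6$.
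\end{lemma}
\begin{proof}
Set $m=\lfloor k^c\rfloor$ and $f(y)=\max\{72^2,\,y^2/(6r)^2\}$. Let $Y\subseteq V(G)$ have size $y>7r/6$, and put $a=\alpha(G[Y])$. We claim that $a>f(y)$.

Suppose that $a\le 72^2$. Then $\binom{m+a-1}{a}\le m^a\le k^{0.6}<r/6$, so by the Erd\H os--Szekeres bound on Ramsey numbers, every subset of $Y$ of size at least $r/6$ contains a clique of order $m$. We can therefore embed the components of $F$ into $G[Y]$ one after another, a contradiction.

Suppose instead that $a\le y^2/(6r)^2$. Then $a\le k^{4c}$, and Lemma \ref{le1} applies to every subset of $Y$ of size at least $y/2\ge\sqrt k$. Each such subset contains a $K_m$-minor with branch sets of size at most $3\sqrt a\le y/(2r)$. Again we find the components of $F$ one after another, now as disjoint minors. This is possible since at most $r$ branch sets, and so at most $y/2$ vertices, are ever used. This contradiction proves the claim.

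Now remove maximum independent sets from $G$ until at most $7r/6$ vertices remain, and let $X$ be the remaining set. A step starting with $y$ vertices removes more than $f(y)$ of them. As $f$ is non-decreasing, the number of steps is at most
$$
\int_0^\infty\frac{dy}{f(y)}=\frac{432r}{72^2}+\frac{36r^2}{432r}=\frac r6\,.\qedhere
$$
\end{proof}

\begin{lemma}\label{le3}
Let $x\ge k^{1-c}$, and let $F$ be a fragmented graph on at most $k$ vertices. If $|G|\le k^{1+c}$, $\chi(G)\ge k-x$, and $G$ has no $F$-minor, then $\omega(G)\ge k-5x$.
\end{lemma}
\begin{proof}
Let $Q$ be a maximum clique of $G$, write $|Q|=k-z$, and suppose that $z>5x$. Embed components of $F$ into $Q$ as long as they fit. The other components form a graph $F'$ on at most $r:=z+k^c$ vertices, and $G-Q$ has no $F'$-minor. Lemma \ref{le2}, applied to $G-Q$, gives a set $X$ for which $G'=G[Q\cup X]$ satisfies
$$
|G'|\le k-z+\frac{7r}6\qquad\text{and}\qquad \chi(G')\ge k-x-\frac r6\,.
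$$
If a maximal matching in the complement of $G'$ has $\mu$ edges, then $\chi(G')\le |G'|-\mu$ and $\omega(G')\ge|G'|-2\mu$. Therefore
$$
k-z=\omega(G')\ge 2\chi(G')-|G'|\ge k-2x-\frac z2-\frac{3k^c}2\,.
$$
This gives $z\le 4x+3k^c\le 5x$, a contradiction.
\end{proof}

Our last lemma provides the branch sets for the vertices of $S$. The way we keep them small is the familiar argument that connects a dominating set at the cost of two vertices per component, as in Duchet and Meyniel \cite{DM}.

\begin{lemma}\label{le4}
Let $G$ be $\kappa$-connected, and let $U\subseteq V(G)$ satisfy $|U|=u$ and $\delta(G[U])\ge\delta>0$. Put $a=\lceil (4u/\delta)\ln u\rceil$, and let $s\ge 0$ be an integer with $sa\le\min\{\kappa/11,\delta/2\}$. Then there is $U'\subseteq U$ with $|U\setminus U'|\le 3sa$ such that $K_s\vee G[U']$ is a minor of $G$.
\end{lemma}
\begin{proof}
Deleting at most $sa$ vertices from $G[U]$ leaves a nonempty graph of minimum degree at least $\delta/2$. In this graph, $a$ independent uniform samples fail to dominate a given vertex with probability at most $e^{-a\delta/(2u)}\le u^{-2}$, so there is a dominating set of size at most $a$. Hence we can choose disjoint nonempty sets $I_1,\ldots,I_s$ of size at most $a$, where $I_i$ is a dominating set of $G[U\setminus(I_1\cup\dots\cup I_{i-1})]$. Let $Z$ be their union.

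Assign to each $z\in Z$ two neighbors $z',z''\notin Z$, all of them distinct. This can be done as $\delta(G)\ge 11sa$. Order each $I_i$, and for every two consecutive vertices $z,w$ of $I_i$ form the pair $z'',w'$. The graph $G-Z$ is $10sa$-connected, so by (C) it contains disjoint paths joining all these pairs. We obtain disjoint connected sets $B_1,\ldots,B_s$ with $B_i\cap Z=I_i$.

We next replace $B_i$ by a connected subset $T_i$ having few vertices in $U$. Start with $T_i=I_i$. While $G[T_i]$ is disconnected, add to $T_i$ a shortest path $v_0,\ldots,v_p$ of $G[B_i]$ between distinct components of $G[T_i]$. Its internal vertices are not yet in $T_i$. If such a vertex $v_j$ belongs to $U$, then it lies in $U\setminus Z$ and so has a neighbor in $I_i$. This neighbor cannot share a component with both $v_0$ and $v_p$, so the minimality of the path forces $j\in\{1,p-1\}$. Thus each of the at most $a-1$ steps adds at most two vertices of $U$, and in the end $|T_i\cap U|\le 3a$.

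Let $U'=U\setminus(T_1\cup\dots\cup T_s)$. Every vertex of $U'$, and every vertex of $I_j$ with $j>i$, has a neighbor in $I_i\subseteq T_i$. Contracting the sets $T_i$ gives the required minor.
\end{proof}

\noindent
{\bf Proof of Theorem \ref{th2}.}\,
Suppose that the theorem fails, and let $G$ be a $k$-minimal graph with no $H$-minor. Put $s=|S|$ and $F=H-S$. Then $F$ is fragmented and $H\subseteq K_s\vee F$. Note that $L\ge\ln k$ is large. We first record four observations.

\begin{itemize}
\item[(i)] \emph{For $j\in\{2,7\}$, every subgraph of $G$ of average degree at least $k/L^j$ contains a subgraph with at most $kL^{2j+2}$ vertices and minimum degree at least $k/L^{2j+1}$.}

Indeed, $G$ has no $K_k$-minor, so by (A) it has no minor of average degree at least $D=30k\sqrt L$. Now apply (B).

\item[(ii)] \emph{If $U\subseteq V(G)$, $|U|\le kL^{33}$ and $\delta(G[U])\ge k/L^{15}$, then there is $U'\subseteq U$ with $|U\setminus U'|\le k/L^{16}$ such that $G[U']$ has no $F$-minor.}

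To see this, apply Lemma \ref{le4} with $\delta=k/L^{15}$. Here $a\le\lceil 8L^{48}\ln k\rceil\le L^{50}$, so $sa\le k/L^{20}$, and the required connectivity is given by (D). An $F$-minor in $G[U']$ would yield an $H$-minor in $G$.

\item[(iii)] \emph{A graph with disjoint complete minors of orders $n_1,\ldots,n_p$, where $\sum_i(n_i-k^c)\ge k$, has an $F$-minor.}

Simply fill these complete graphs in turn with components of $F$.

\item[(iv)] \emph{The graph $F$ has an independent set of at least $k/(12L)$ vertices, each of degree at most $2L$ in $F$.}

This holds since at least $|F|/2\ge k/4$ vertices of $F$ have degree at most $2L$.
\end{itemize}

We now show that $G$ contains a large clique. Take a maximal family of disjoint subgraphs of $G$, each with at most $kL^{16}$ vertices and minimum degree at least $k/L^{15}$. By (i) the family is nonempty. Suppose that it has at least $p=\lceil 2L^{16}\rceil$ members, and apply (ii) to the union $U$ of $p$ of them. Inside $U'$ each of these $p$ subgraphs retains minimum degree at least $k/(2L^{15})$, so by (A) it has a complete minor of order at least $k/L^{16}$. Then $G[U']$ has an $F$-minor by (iii), a contradiction.

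Thus the family has fewer than $p$ members, and we can apply (ii) to the union $U$ of all of them. By (i) and maximality, every subgraph of $G-U$ has average degree less than $k/L^7$. Hence $\chi(G-U)\le k/L^7+1$, and
$$
\chi(G[U'])\ge k-\frac{k}{L^7}-1-\frac{k}{L^{16}}\ge k-\frac{2k}{L^7}\,.
$$
As $|U'|\le kL^{33}\le k^{1+c}$ and $2k/L^7\ge k^{1-c}$, Lemma \ref{le3} gives a clique $Q$ with
$$
k-\frac{10k}{L^7}\le |Q|\le k-1\,,
$$
where the upper bound holds because $G$ has no $H$-minor.

Next, $G-Q$ has average degree less than $k/L^2$. Otherwise, by (i), it has a subgraph $J$ with at most $kL^6$ vertices and minimum degree at least $k/L^5$. Apply (ii) to $U=Q\cup V(J)$. The set $Q\cap U'$ is a clique of order at least $k-11k/L^7$, and by (A) the part of $J$ inside $U'$ has a complete minor of order at least $k/L^6$. Once more (iii) gives an $F$-minor in $G[U']$, which is impossible.

We use this to prove that
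\begin{equation}\label{order}
|G|\le k+\frac{25k}{L^7}\,.
\end{equation}
Suppose not. At least half of the vertices of $G-Q$ have degree at most $2k/L^2$ in $G-Q$, so we can choose a set $Y$ of $\lceil 12k/L^7\rceil$ such vertices. Since $\delta(G)\ge k-1\ge|Q|$, each vertex of $Y$ has at most $2k/L^2$ non-neighbors in $Q$. Apply (ii) to $U=Q\cup Y$, and put $Q'=Q\cap U'$ and $Y'=Y\cap U'$. Then $|Q'|\ge 4k/5$ and $|Q'|+|Y'|\ge k+k/L^7$.

By (iv), $F$ has an independent set $I$ of size $|Y'|$ whose vertices have degree at most $2L$. Map $I$ to $Y'$ by a fixed bijection, and map $V(F)\setminus I$ to $Q'$ by a uniformly random injection. At least $k/L^7$ vertices of $Q'$ are left unused. Call $v\in I$ \emph{bad} if some edge of $F$ at $v$ is mapped to a non-edge of $G$. This has probability at most
$$
2L\cdot\frac{2k/L^2}{|Q'|}\le\frac5L\,.
$$
Hence for some injection there are at most $5|Y'|/L<k/L^7$ bad vertices. Move them to distinct unused vertices of $Q'$. As $I$ is independent and $Q'$ is a clique, we get a copy of $F$ in $G[U']$. This contradiction proves (\ref{order}).

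By (\ref{univ}) and (\ref{order}), at least $k-50k/L^7$ vertices of $G$ are adjacent to all other vertices. By (iv), $H$ has an independent set of size at least $k/(12L)\ge 50k/L^7$. Map the vertices of $H$ outside this set to vertices of full degree in $G$, and the independent set to any unused vertices; there are enough of these as $|G|\ge k$. This shows that $H$ is a subgraph of $G$, the final contradiction. \hfill$\Box$

\medskip
\noindent
{\bf Proof of Theorem \ref{th1}.}\,
Write $h=h(H)$. If $h=1$ then $H$ has no edges and there is nothing to prove. Otherwise $k\ge 2^C$, so $k$ is as large as we wish. By the theorem of Alon, Seymour and Thomas \cite{AST}, every $n$-vertex subgraph of $H$ has a set of at most $(h+1)^{3/2}\sqrt n$ vertices whose deletion leaves components of order at most $2n/3$. As in \cite{LT}, we keep deleting such a set from a component with more than $k^c$ vertices, until no such component is left. Let $S$ be the set of deleted vertices.

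Charge each deletion equally to the vertices of the component being split. The components in which a given vertex is charged have orders exceeding $k^c$, and these orders decrease by a factor of at least $3/2$ each time. Therefore
$$
|S|\le k\cdot\frac{(h+1)^{3/2}}{k^{c/2}}\sum_{i\ge0}\Big(\frac23\Big)^{i/2}\le 6(h+1)^{3/2}k^{1-c/2}\,.
$$
Take $L=k^{c/200}$, and recall that $h\le k^{1/C}$. For large $C$ we get $|S|\le k^{1-0.35c}=k/L^{70}$. By (A), the average degree of $H-S$ is $O(h\sqrt{\ln h})$, which for large $C$ is at most $L$. Thus Theorem \ref{th2} applies. \hfill$\Box$

\medskip
The same deduction works in any subgraph-closed class whose $n$-vertex members have such separators of size $O(n^{1-\varepsilon})$, for a fixed $\varepsilon>0$. The charging now gives $|S|=O(k^{1-c\varepsilon})$, and the graphs in such a class have bounded average degree \cite{DN}. So Theorem \ref{th2} applies with $L=\ln k$ to all large members of the class.

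\medskip
\noindent
{\bf Proof of Theorem \ref{th3}.}\,
Put $k=s+t$ and $H=K_s\vee\overline{K_t}$. Let $M$ be a large constant depending only on $C_0$. By choosing $C$ large in terms of $M$, we make $k$ as large and $(s\ln k)/k$ as small as we wish. Call a set $U$ of vertices of a graph \emph{good} if $1.1k\le|U|\le 2Mk$ and $U$ induces a subgraph of minimum degree at least $k/M$. For such a set Lemma \ref{le4} has $a=O(M^2\ln k)$. It follows that every $2k/27$-connected graph with a good set has an $H$-minor.

Suppose that $G$ is a $k$-minimal graph with no $H$-minor. Then $|G|>1.4k$, since otherwise (\ref{univ}) gives $0.2k\ge s$ vertices of full degree. Moreover, $G$ has no minor of average degree at least $6k$. If it did, the second part of (A) would give a $k$-connected minor with at most $6k$ vertices and minimum degree at least $2k$, whose vertex set is good. Hence by (B), every subgraph of $G$ of average degree at least $k/20$ contains a subgraph with at most $Mk$ vertices and minimum degree at least $k/M$.

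Choose disjoint subgraphs of the latter kind until their union $U$ has at least $1.1k$ vertices or no further choice is possible. In the first case $U$ is good. In the second case $G-U$ has average degree less than $k/20$. Then at least nine tenths of its vertices have fewer than $k/2$ neighbors outside $U$, and so at least $k/2-1$ neighbors in $U$. As $0.9|G|>1.2k$, adding some of these vertices to $U$ gives a good set of size $\lceil1.1k\rceil$. In both cases (D) shows that $G$ has an $H$-minor, a contradiction. \hfill$\Box$

\end{document}
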